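\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sn}{\mathcal{S}^{n-1}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\BD}{\mathrm{BD}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\SBV}{\mathrm{SBV}}
\newcommand{\GSBD}{\mathrm{GSBD}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}

\newtheorem{theorem}{Theorem}[section]
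\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[$\BD$-ellipticity characterizes lower semicontinuity]{$\BD$-ellipticity characterizes lower semicontinuity of brittle and cohesive surface energies in $\GSBD$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a surface energy depending on the traces and the normal of a crack is lower semicontinuous on $\GSBD$ if and only if its density is $\BD$-elliptic. This is the counterpart for linearized elasticity of Ambrosio's theorem in $\SBV$, and it settles a problem left open by Friedrich, Perugini \& Solombrino. The result holds in every dimension. It requires only equi-integrable strains, and it covers unbounded densities as well as cohesive laws that give no control on the area of the crack. For coercive densities we also show that the relaxed energy is given by the $\BD$-elliptic envelope. The proof replaces the coarea formula by a removal argument for cracks, a packing estimate obtained from integral geometry, and a rounding procedure on Whitney cubes.

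\medskip
\noindent\textsc{MSC (2020):} 49J45, secondary: 49Q20, 74R10, 28A75

\noindent\textsc{Keywords:} lower semicontinuity, $\BD$-ellipticity, cohesive fracture, piecewise rigid functions, relaxation

\end{abstract}

\maketitle

\section{Introduction}
Variational models of fracture assign to a displacement $u\colon\Omega\to\R^n$ the crack energy
\begin{equation}\label{energy}
\Fcal(u)=\int_{J_u}g(u^+,u^-,\nu_u)\dd\Hn .
\end{equation}
Here $\Omega\subset\R^n$, $n\geq2$, is open and bounded, $J_u$ is the jump set of $u$, $\nu_u$ its normal, and $u^\pm$ are the two traces. A constant density describes brittle fracture, while in cohesive models $g$ depends on the opening $[u]=u^+-u^-$. In linearized elasticity the bulk energy controls only the symmetric part $e(u)$ of the gradient, and the natural space is Dal Maso's $\GSBD(\Omega)$ \cite{DM13}. To use the direct method, one has to know for which $g$ the functional $\Fcal$ is lower semicontinuous on this space.

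When the full gradient is controlled, the answer has been known since 1990. Ambrosio \& Braides \cite{AB90} characterized lower semicontinuity on piecewise constant functions by \emph{$\BV$-ellipticity}, that is, by the minimality of flat interfaces. Ambrosio \cite{Amb90} showed that the same condition suffices in $\SBV$, along uniformly bounded sequences. His proof uses the coarea formula to replace a function with small gradient by a piecewise constant one.

For the symmetric gradient, piecewise constant functions give way to piecewise rigid ones. Friedrich, Perugini \& Solombrino \cite{FPS21} call $g$ \emph{$\BD$-elliptic} if
\begin{equation}\label{elliptic}
g(a,b,\eta)\leq\int_{J_w}g(w^+,w^-,\nu_w)\dd\Hn
\end{equation}
for all piecewise rigid functions $w$ on the unit cube $Q_\eta$ that agree near $\partial Q_\eta$ with the flat jump from $b$ to $a$ with normal $\eta$. They proved that, for bounded and uniformly continuous $g$, this condition characterizes lower semicontinuity on piecewise rigid functions. They also pointed out that a characterization in $\GSBD^p$ was missing, because no coarea formula is available there.

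Accordingly, the known sufficient conditions are structural. The main one is \emph{symmetric joint convexity} \cite{FPS21}, which represents $g$ as a supremum of expressions that can be integrated by parts. It extends the examples in \cite{BCD98,GZ08,DOT17}; see \cite{DS22} for a nonautonomous version. Engl, Kreisbeck \& Morandotti \cite{EKM26} proved that $\BD$-ellipticity reduces to symmetric biconvexity when $g$ is a positively $1$-homogeneous function of the opening, and noted that such densities, being unbounded, are not covered by the characterization in \cite{FPS21}. In the existence theory of \cite{CC23}, lower semicontinuity of the surface term is an assumption. Relaxed energies have an integral representation \cite{CFS20}, and their surface density was identified in \cite{FPS23} when $g$ does not depend on the traces. The closest substitute for the coarea formula is the planar piecewise Korn inequality \cite{Fri18,FS18}. It needs a bound on the length of the crack and on $e(u)$ in $L^2$.

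In this paper we show that $\BD$-ellipticity alone is sufficient. We fix a concave nondecreasing function $\vt\colon(0,\infty)\to(0,\infty)$ and set $\vt(0)=0$. Typical choices are multiples of $1$, $1+t$, $t$, $\min\{t,1\}$ and $t^\gamma$ with $0<\gamma<1$. The density $g(a,b,\eta)$ is defined for $a\neq b$ in $\R^n$ and $\eta\in\Sn$, and we consider the hypotheses
\begin{itemize}
\item[(H1)] $g(a,b,\eta)=g(b,a,-\eta)$ and $0\leq g(a,b,\eta)\leq\vt(|a-b|)$;
\item[(H2)] for every $R>0$, $g$ is uniformly continuous on $\{|a-b|\geq1/R,\ \vt(|a-b|)\leq R\}\times\Sn$;
\item[(H3)] $g(a,b,\eta)\geq c\,\vt(|a-b|)$ for some $c\in(0,1]$.
\end{itemize}
If $\vt$ is unbounded, then (H2) holds for every continuous function of $(a-b,\eta)$. For $u_k,u\in\GSBD(\Omega)$ we say that $u_k\to u$ \emph{$\vt$-weakly} if
\[
u_k\to u\text{ in measure},\qquad (e(u_k))_k\text{ is equi-integrable},\qquad \sup_k\int_{J_{u_k}}\vt(|[u_k]|)\dd\Hn<\infty .
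\]

\begin{theorem}[Characterization of lower semicontinuity]\label{theo:lsc}
Let $g$ satisfy {\rm(H1)} and {\rm(H2)}. Then $\Fcal$ is lower semicontinuous along $\vt$-weakly converging sequences in $\GSBD(\Omega)$ if and only if $g$ is $\BD$-elliptic.
\end{theorem}

For constant $\vt$, this gives the characterization in $\GSBD^p$ asked for in \cite{FPS21}, for all $n\geq2$ and $p>1$. If $\vt(0+)=0$, the areas $\Hn(J_{u_k})$ may be unbounded or infinite. No $L^\infty$-bound on $u_k$ is needed, even for unbounded $g$. The link between the growth of $g$ and the bound on the jumps cannot be dropped, see Example~\ref{ex:wedge}.

The \emph{$\BD$-elliptic envelope} $g_\BD(a,b,\eta)$ is the infimum of the right-hand side of \eqref{elliptic} over test functions with finitely many pieces. It was computed in \cite{EKM26} for $1$-homogeneous densities. Our second result shows that it is the relaxed density on all of $\GSBD$.

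\begin{theorem}[Relaxation]\label{theo:relax}
Let $g$ satisfy {\rm(H1)--(H3)}, and let $u\in\GSBD(\Omega)$ with $\Fcal(u)<\infty$. Then
\[
\min\Big\{\liminf_{k\to\infty}\Fcal(u_k): u_k\to u\ \vt\text{-weakly}\Big\}=\int_{J_u}g_\BD(u^+,u^-,\nu_u)\dd\Hn,
\]
and the minimum is attained by a sequence with $e(u_k)\to e(u)$ in $L^1$.
\end{theorem}

Both theorems follow from a cell formula, Theorem~\ref{theo:cell}, which says that strains that are small in $L^1$ cannot lower the energy of an interface much below $g_\BD$. The $L^1$-norm of the strain scales like a surface energy. There is thus no decay to exploit at small scales, and the errors have to be summed over all scales.

The proof has three parts. We first take an almost minimizer of a penalized problem and show that most of its energy lies on a closed set $K$ near which the function is far from rigid at every scale. This is an elimination argument in the spirit of \cite{DCL89}, but it allows for a small exceptional set. Next, we show that $K$ is flat at most locations and scales, a form of the weak geometric lemma of \cite{DS93}. Here we adapt the idea of Cheeger, Kleiner \& Naor \cite{CKN11} of counting non-monotone behavior along lines. Slicing has also been used to prove uniform rectifiability for Griffith minimizers \cite{Lab26}. Finally, we replace the function by rigid motions on the Whitney cubes of $\R^n\setminus K$, and round these to a piecewise rigid function. Whitney-type constructions in $\GSBD$ appear in \cite{CCI19,CCS22}, and our rule of selecting the first candidate within a random distance is reminiscent of \cite{CKR05}. No Korn inequality is used.

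\subsection*{Organization of this paper}
Section~\ref{sec:prelim} fixes the notation and provides Poincar\'e-type inequalities. Section~\ref{sec:geometry} contains the packing estimate and the rounding procedure, neither of which involves $g$. In Section~\ref{sec:main} we prove the cell formula and deduce Theorems~\ref{theo:lsc} and~\ref{theo:relax}. We end with a characterization for energies with a bulk term, and with an example.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We write $|E|$ for the Lebesgue measure of $E\subset\R^n$ and $\|p\|_E=\sup_E|p|$. For $\eta$ in the unit sphere $\Sn$, $Q_\eta$ is an open unit cube with center $0$ and an edge parallel to $\eta$. The function $u_{a,b,\eta}$ equals $a$ on $\{x\cdot\eta\geq0\}$ and $b$ elsewhere. The open cube with center $x$ and side $r$ is $Q(x,r)$. All cubes in a given argument have edges parallel to one orthonormal frame, which is that of $Q_\eta$ when $\eta$ is fixed. A cube $Q$ has center $x_Q$ and side $\ell(Q)$, and $tQ=Q(x_Q,t\ell(Q))$. Dyadic cubes are half-open, and a \emph{dyadic number} is an integer power of $2$. We fix
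\[
\Lambda\coloneqq200\sqrt n .
\]
Unless stated otherwise, $C$ denotes constants that depend only on $n$.

A \emph{rigid motion} is an affine map $\R^n\to\R^n$ with skew-symmetric gradient. A function is \emph{piecewise rigid} if it is a rigid motion on each set of a Caccioppoli partition. We refer to \cite{AFP00} for such partitions and for the standard density and covering theorems.

A \emph{gauge} is a concave, nondecreasing Lipschitz function $\psi\colon[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. Gauges are subadditive and satisfy $\psi(st)\leq s\psi(t)$ for $s\geq1$, and the same holds for $\vt$. For $v\in\GSBD(\Omega)$ we set
\[
\mu^\psi_v\coloneqq\psi'(0)\,|e(v)|\,\Lcal^n+\psi(|[v]|)\,\Hn\mres J_v .
\]
This measure is nondecreasing in $\psi$.

\subsection{Auxiliary results}
If $p$ is affine, $t\geq1$, and $E\subset Q$ has measure at least $|Q|/4$, then
\begin{equation}\label{affine}
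\|p\|_{tQ}\leq t\|p\|_Q,\qquad\|p\|_Q\leq C\|p\|_E,\qquad|Q|\,\psi(\|p\|_Q)\leq C\int_Q\psi(|p|)\dd x .
\end{equation}
The first two inequalities are elementary, and the third follows from the second.

Let $v\in\GSBD(\Omega)$. By \cite[Theorems 6.2, 8.1, 9.1]{DM13}, the set $J_v$ is countably rectifiable. Moreover, on almost every line with direction $\xi$, the function $v\cdot\xi$ is locally in $\SBV$, with derivative $e(v)\xi\cdot\xi$ and with jumps of size $|[v]\cdot\xi|$ at the points of $J_v$. For a line $L$ we put
\[
m_L\coloneqq\psi'(0)|e(v)|\,\mathcal H^1\mres(L\cap\Omega)+\psi(|[v]|)\,\mathcal H^0\mres(L\cap J_v),\qquad d_v(x,y)\coloneqq\frac{|(v(x)-v(y))\cdot(x-y)|}{|x-y|}.
\]
Let $\mathrm dL$ be the invariant measure on lines. For a.e.\ $L$, a.e.\ $x,y\in L$ with $[x,y]\subset\Omega$, and all Borel sets $B\subset\Omega$, subadditivity and the area formula give
\begin{equation}\label{slicing}
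\psi(d_v(x,y))\leq m_L([x,y]),\qquad\int m_L(B)\dd L\leq C\mu_v^\psi(B).
\end{equation}
Since $\mathrm dx\dd y=C|x-y|^{n-1}\dd\mathcal H^1(x)\dd\mathcal H^1(y)\dd L$, every cube $Q\subset\Omega$ satisfies
\begin{equation}\label{pairs}
\int_Q\int_Q\psi(d_v(x,y))\dd x\dd y\leq C\ell(Q)^{n+1}\mu_v^\psi(Q).
\end{equation}

The next lemma is the simplex argument of Chambolle, Conti \& Francfort \cite{CCF16}.

\begin{lemma}\label{lem:test}
Let $v\colon Q\to\R^n$ be measurable and $s\geq0$. There is a rigid motion $p$ with
\[
|\{x\in Q:|v-p|>Cs\}|\leq C|Q|^{-1}\Lcal^{2n}(\{(x,y)\in Q\times Q:d_v(x,y)>s\}).
\]
\end{lemma}
\begin{proof}
We may assume that $\ell(Q)=1$ and that the measure $\beta$ of $\{d_v>s\}$ is small. Fix small balls $B_0,\dots,B_n\subset Q$ around the vertices of a nondegenerate simplex. By Chebyshev's inequality, there are $x_i\in B_i$ such that $d_v(x_i,x_j)\leq s$ for $i\neq j$, and $\max_id_v(x_i,y)\leq s$ for all $y$ outside a set of measure at most $C\beta$. The affine map interpolating $v$ at the points $x_i$ has symmetric gradient of norm at most $Cs$. Hence some rigid motion $p$ satisfies $|v(x_i)-p(x_i)|\leq Cs$ for all $i$. For $y$ as above, $z=v(y)-p(y)$ satisfies $|z\cdot(y-x_i)|\leq Cs$. Thus $|z\cdot(x_i-x_0)|\leq Cs$ for all $i$, and $|z|\leq Cs$.
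\end{proof}

\begin{lemma}[Poincar\'e-type inequalities]\label{lem:poincare}
Let $Q$ be an open cube of side $\ell$, let $v\in\GSBD(Q)$, let $\psi$ be a gauge, and write $\mu=\mu_v^\psi$.
\begin{itemize}
\item[$i)$] For every $s>0$ there is a rigid motion $p$ with $|\{|v-p|>s\}|\leq C\ell\mu(Q)/\psi(s)$.
\item[$ii)$] If $p$ is a rigid motion and $|\{|v-p|>s\}|\leq\kappa|Q|$ with $0<\kappa\leq\frac12$, then
\[
\int_Q\psi(|v-p|)\dd x\leq C\psi(s)\ell^n+C\kappa^{1/n}\ell\mu(Q).
\]
\item[$iii)$] There is a rigid motion $p$ with $\int_Q\psi(|v-p|)\dd x\leq C\ell\mu(Q)$. If $|v|\leq R$ on at least half of $Q$, one can choose it with $\|p\|_Q\leq CR$.
\item[$iv)$] If $v_k\to0$ in measure and $\sup_k\mu^\psi_{v_k}(Q)<\infty$, then $\int_Q\psi(|v_k|)\dd x\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
$i)$ Apply Lemma~\ref{lem:test} with $s/C$ in place of $s$, and use \eqref{pairs}.

$ii)$ We may take $p=0$. Divide $Q$ into congruent cubes $q$ of side $\rho$, where $(2\kappa)^{1/n}\ell\leq\rho\leq2(2\kappa)^{1/n}\ell$. Then $|v|\leq s$ on at least half of each $q$. For $x\in q$ and $C$ large, the inequality $|v(x)||x-y|\leq C|v(x)\cdot(x-y)|$ holds for three quarters of the points $y\in q$. Hence $|v(x)|\leq C(s+d_v(x,y))$ for a quarter of them, and
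\[
\psi(|v(x)|)\leq C\psi(s)+C\rho^{-n}\int_q\psi(d_v(x,y))\dd y .
\]
Integrate over $q$, apply \eqref{pairs}, and sum over $q$.

$iii)$ Let $\Theta=\mu(Q)/\ell^{n-1}$, and let $C_0$ be the constant in $i)$. If $\Theta=0$, then $v$ is a rigid motion by \eqref{pairs} and Lemma~\ref{lem:test}. If $2C_0\Theta\geq\sup\psi$, take $p=0$. Otherwise choose $s$ with $\psi(s)=2C_0\Theta$, and combine $i)$ with $ii)$ for $\kappa=\frac12$. Now let $|v|\leq R$ on half of $Q$. If $\|p\|_Q>CR$ with $C$ large, then $|v-p|\geq R$ on a quarter of $Q$ by \eqref{affine}. This forces $\psi(R)\leq C\Theta$, and $ii)$ shows that $p$ can be replaced by $0$.

$iv)$ Apply $ii)$ with $p=0$ and arbitrarily small $s$ and $\kappa$.
\end{proof}

\section{Flatness and piecewise rigid approximation}\label{sec:geometry}
\subsection{A packing estimate}
\begin{definition}[Almost rigid and flat cubes]\label{def:flat}
Let $v$ be measurable and $\delta_0,\kappa>0$. A cube $Q$ is \emph{almost rigid} if there is a rigid motion $p$ with
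\[
|\{x\in Q:|v-p|>\delta_0\}|<\kappa|Q|.
\]
It is \emph{flat} if there is a hyperplane $\Pi$ such that $Q(z,\ell(Q))$ is almost rigid for all $z\in\Lambda Q$ with $\dist(z,\Pi)\geq\diam Q$.
\end{definition}

\begin{proposition}[Most cubes are flat]\label{prop:flat}
Let $\psi$ be a gauge and $v\in\GSBD(\Omega)$. Then
\[
\sum\big\{\ell(Q)^{n-1}:Q\text{ dyadic and not flat},\ 2\Lambda Q\subset\Omega\big\}\leq C(n,\psi,\delta_0,\kappa)\,\mu_v^\psi(\Omega).
\]
\end{proposition}
\begin{proof}
Call a line $L$ \emph{$\tau$-simple for $Q$} if $m_L(2\Lambda Q\setminus I)\leq2\tau$ for some closed segment $I\subset L$ of length $\tau\ell(Q)$. We claim that there is $\tau=\tau(n,\psi,\delta_0,\kappa)\in(0,1)$ such that
\begin{equation}\label{claim}
Q\text{ not flat}\quad\Longrightarrow\quad\int_{\{L\text{ not $\tau$-simple for }Q\}}\mathrm dL\geq\tau\ell(Q)^{n-1}.
\end{equation}
By scaling, let $\ell(Q)=1$, and put $B=2\Lambda Q$. If the claim is false, there are $v_k\in\GSBD(B)$ for which $Q$ is not flat, although the lines that are not $\tau_k$-simple have measure less than $\tau_k=2^{-k}$. Choose $s_k\to0$ with $\psi(s_k)>2\tau_k$ for large $k$. On a.e.\ $\tau_k$-simple line, with segment $I_k$, \eqref{slicing} yields
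\begin{equation}\label{simple}
d_{v_k}(x,y)\leq s_k\quad\text{for a.e.\ }x,y\in L\cap B\text{ with }[x,y]\cap I_k=\emptyset .
\end{equation}

\textit{Step 1: A limit partition.}
Divide $B$ into $2^{jn}$ congruent cubes $q$ of side $\rho=2^{1-j}\Lambda$. By \eqref{simple}, the pairs $(x,y)$ with $|x-y|\leq\sqrt n\rho$ and $d_{v_k}(x,y)>s_k$ have measure at most $C\rho^n(\rho+\tau_k)+C\tau_k$. Lemma~\ref{lem:test} therefore gives rigid motions $p_k^q$ with
\begin{equation}\label{levelj}
\limsup_{k\to\infty}\sum_q|\{x\in q:|v_k-p_k^q|>Cs_k\}|\leq C2^{-j}.
\end{equation}
We group these motions as in \cite{CC23}. After passing to a subsequence, any two cubes $q,q'$, of any levels, satisfy one of two alternatives. Either $p_k^q-p_k^{q'}\to0$, and we call them equivalent. Or the norm of $p_k^q-p_k^{q'}$ stays away from $0$, and the normalized differences converge to a nonzero rigid motion.

Let $i_j(x)$ be the equivalence class of the cube of level $j$ that contains $x$. For large $k$, almost every $x$ with $i_j(x)\neq i_{j+1}(x)$ lies in one of the exceptional sets in \eqref{levelj} of level $j$ or $j+1$. By Fatou's lemma, $|\{i_j\neq i_{j+1}\}|\leq C2^{-j}$. Hence, for a.e.\ $x$, the class $i_j(x)$ is eventually equal to some $i(x)$. Let $P_i=\{x\in B:i(x)=i\}$, and pick a representative $(p_k^i)_k$ of each class. By \eqref{levelj}, $v_k-p_k^i\to0$ in measure on $P_i$, and almost everywhere along a further subsequence.

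\textit{Step 2: The partition is given by a hyperplane.}
For $i\neq i'$ and a.e.\ $(x,y)\in P_i\times P_{i'}$ we have
\[
(v_k(x)-v_k(y))\cdot(x-y)=(p_k^i-p_k^{i'})(x)\cdot(x-y)+o(1).
\]
A nonzero rigid motion $p$ satisfies $p(x)\cdot(x-y)\neq0$ for a.e.\ $(x,y)$. Thus $\liminf_kd_{v_k}(x,y)>0$.

On the other hand, by the Borel--Cantelli lemma, a.e.\ line is $\tau_k$-simple for all large $k$, and a.e.\ point $y$ on it lies outside $I_k$ for all large $k$. If such a point $y$ lies between $x$ and $z$, then $I_k$ misses $[x,y]$ or $[y,z]$. By \eqref{simple},
\[
i(tx+(1-t)z)\in\{i(x),i(z)\}\quad\text{for a.e.\ }(x,z,t)\in B\times B\times(0,1).
\]
Let $E$ be any union of sets $P_i$, and let $E^1$ be its set of density points. For a.e.\ $t$, the continuous function $\chi_{\{tx\,:\,x\in E\}}*\chi_{\{(1-t)z\,:\,z\in E\}}$ vanishes a.e.\ outside $E$. It is positive at $tx+(1-t)z$ whenever $x,z\in E^1$, so this point is interior to $E^1$. Taking $x=z$ shows that $E^1$ is open, and it follows that $E^1$ is convex.

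Applying this to $P_i$ and to $B\setminus P_i$, we see that each $P_i$ is, up to a null set, the intersection of $B$ with a half-space. Suppose that two of these sets, say $P_1$ and $P_2$, have positive measure, and let $\Pi$ be the hyperplane bounding $P_1$. A segment from $P_1^1$ to $P_2^1$ crosses $\Pi$ at an interior point of $(P_1\cup P_2)^1$. Therefore $P_2$ is bounded by $\Pi$ as well, and $P_1\cup P_2=B$ up to a null set. If only one $P_i$ has positive measure, let $\Pi$ be arbitrary.

For large $k$, the set $\{x\in B:|v_k(x)-p_k^{i(x)}(x)|>\delta_0\}$ has measure less than $\kappa$. Then all unit cubes in $B\setminus\Pi$ are almost rigid, so $Q$ is flat for $v_k$. This contradiction proves \eqref{claim}.

\textit{Step 3: Counting along a line.}
Fix $L$ with $m_L(\Omega)<\infty$. Taking quantiles of $m_L$, we find a set $X\subset L$ of at most $m_L(\Omega)/\tau$ points such that each component of $L\setminus X$ has measure at most $\tau$. Enumerate $X$ as $z_1,z_2,\dots$, always choosing a point farthest from the previous ones. The numbers $r_1=\infty$ and $r_j=\dist(z_j,\{z_1,\dots,z_{j-1}\})$ are nonincreasing.

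Suppose that $L$ is not $\tau$-simple for a dyadic cube $Q$ of side $\ell$. Then $X\cap2\Lambda Q$ contains two points at distance greater than $\tau\ell$. Each of them is within $\tau\ell/3$ of a point $z_j$ with $r_j\geq\tau\ell/3$. These two points $z_j$ are distinct, and the later one satisfies
\[
\tau\ell/3\leq r_j\leq C\ell,\qquad|z_j-x_Q|\leq C\ell .
\]
For a given $j$, at most $C(n,\tau)$ dyadic cubes have these properties. Hence $L$ fails to be $\tau$-simple for at most $C(n,\tau)m_L(\Omega)$ cubes. We integrate over $L$ and conclude by \eqref{claim} and \eqref{slicing}.
\end{proof}

\subsection{Rounding on Whitney cubes}\label{subsec:whitney}
Let $K\subset\R^n$ be closed with locally finite $\Hn$-measure, let $h\leq\frac1{20}$ be a dyadic number, and set $d(x)=\min\{\dist(x,K),h\}$. Let $\Wcal$ be the family of maximal dyadic cubes with $10\diam Q\leq\inf_Qd$. These cubes partition $\R^n\setminus K$ and satisfy
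\begin{equation}\label{whitney}
10\diam Q\leq d\leq22\diam Q\quad\text{on }\overline Q .
\end{equation}
The sides of touching cubes differ at most by a factor $2$. The cubes $5Q$ are disjoint from $K$ and have bounded overlap. We call $Q\in\Wcal$ \emph{regular} if $\Lambda\ell(Q)\leq h$ and $K\cap\Lambda Q$ lies within distance $\diam Q$ of a hyperplane.

Given rigid motions $(p_Q)_{Q\in\Wcal}$ and $\delta>0$, we set $\bar v=p_Q$ on $Q$ and
\begin{gather*}
\omega_Q=\max\{\|p_Q-p_{Q'}\|_Q:Q'\in\Wcal\text{ touches }Q\},\qquad Y=\bigcup_{\omega_Q>\delta}\partial Q,\\
S=\sum_{Q\in\Wcal}\min\Big\{\frac{\omega_Q}\delta,1\Big\}\ell(Q)^{n-1},\qquad W=\sum\big\{\ell(Q)^{n-1}:Q\in\Wcal\text{ not regular},\ Q\cap2Q_\eta\neq\emptyset\big\}.
\end{gather*}
Note that $\Hn(Y)\leq CS$. The following result takes the place of the coarea formula.

\begin{proposition}[Rounding]\label{prop:round}
For every $\theta\in(0,1]$ there is $T=T(n,\theta)\geq1$ with the following property. If $W+S<\infty$ and $a,b\in\R^n$ satisfy $|a-b|\geq T\delta$, then there is a piecewise rigid function $w$ on $Q_\eta$ such that
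\[
|w-\bar v|\leq T\delta\ \text{ on }Q_\eta\setminus K,\qquad w=\bar v\ \text{ on }\{\bar v\in\{a,b\}\},\qquad\Hn\big(J_w\setminus(K\cup Y)\big)\leq\theta(W+S).
\]
\end{proposition}
\begin{proof}
Write $V=W+S$.

\textit{Step 1: Parents.}
Let $Q$ be regular with hyperplane $\Pi$, and let $\xi$ be a unit normal of $\Pi$ that points away from $\Pi$ at $x_Q$. For $0\leq s\leq50\diam Q$, the point $x_Q+s\xi$ has distance at least $50\diam Q$ from $\R^n\setminus\Lambda Q$. Hence
\[
\max\{10\diam Q-s,\ s-\diam Q\}\leq d(x_Q+s\xi)\leq72\diam Q .
\]
By \eqref{whitney}, all Whitney cubes meeting this segment are comparable to $Q$ in size, and the cube $\pi Q$ containing its endpoint has side $4\ell(Q)$. By \eqref{affine}, $\sigma_Q\coloneqq\|p_Q-p_{\pi Q}\|_Q$ is at most $C$ times the sum of $\omega_{Q'}$ over the cubes $Q'$ meeting the segment. Each $Q'$ occurs for a bounded number of cubes $Q$, so
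\begin{equation}\label{sigma}
\sum_{Q\text{ regular}}\min\{\sigma_Q/\delta,1\}\,\ell(Q)^{n-1}\leq CS .
\end{equation}

\textit{Step 2: Roots.}
Set $\Phi(Q)=0$ if $Q$ is not regular, and $\Phi(Q)=\Phi(\pi Q)+\sigma_Q$ otherwise. Given $t_0\in[0,\delta)$, call $Q$ a \emph{root} if it is not regular or if the interval $(\Phi(\pi Q),\Phi(Q)]$ meets $t_0+\delta\mathbb Z$. Averaging and \eqref{sigma} provide $t_0$ for which
\begin{equation}\label{roots}
\sum\{\ell(R)^{n-1}:R\text{ a root meeting }2Q_\eta\}\leq CV .
\end{equation}
For $x\in Q_\eta\setminus K$, let $Q_0\in\Wcal$ contain $x$, put $Q_{j+1}=\pi Q_j$, and stop at the first root $Q_m\eqqcolon R(x)$. Summing a geometric series gives $\dist(x,Q_j)\leq17\diam Q_j$. In particular, $R(x)$ meets $2Q_\eta$. The choice of the roots ensures that $\sum_{j<m}\sigma_{Q_j}<\delta$. Therefore, with a constant $C_1=C_1(n)\geq1$,
\begin{equation}\label{drift}
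|\bar v(x)-p_{Q_j}(x)|\leq C_1\delta\quad\text{and}\quad|\nabla p_{Q_0}-\nabla p_{Q_j}|\leq G(x)\coloneqq C\sum_{i<m}\frac{\sigma_{Q_i}}{\ell(Q_i)}\qquad\text{for }j\leq m .
\end{equation}
A cube $Q$ that is not a root has $\sigma_Q<\delta$ and contributes to $G$ on a set of measure at most $C\ell(Q)^n$. So \eqref{sigma} yields
\begin{equation}\label{G}
\int_{Q_\eta}G\dd x\leq C\delta S .
\end{equation}

\textit{Step 3: Lists of rigid motions.}
Let $A\geq1$ be a dyadic number and $N\in\N$. For a root $R$, the set $P_R=\{x\in Q_\eta\setminus K:R(x)=R\}$ has diameter at most $C\ell(R)$. Translate the dyadic cubes by a vector in $[0,Ah)^n$, and call the translates \emph{grid cubes}. Let $\Sigma_R$ be the union of the boundaries of the grid cubes of side $A\ell(R)$. The mean of $\Hn(P_R\cap\Sigma_R)$ over all translations is $n|P_R|/(A\ell(R))$. By \eqref{roots}, we can fix the translation so that $\Gamma'=\bigcup_R(P_R\cap\Sigma_R)$ satisfies $\Hn(\Gamma')\leq CV/A$.

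Let $\Zcal$ consist of all grid cubes $Z$ such that, for some root $R$, $Z$ has side $A\ell(R)$ and meets $P_R$. By \eqref{whitney}, this family is locally finite in $\R^n\setminus K$, and by \eqref{roots},
\begin{equation}\label{Zsum}
\sum_{Z\in\Zcal}\ell(Z)^{n-1}\leq CA^{n-1}V .
\end{equation}
The \emph{generation} of $Z\in\Zcal$ is the number of cubes in $\Zcal$ that strictly contain it. Let $\Zcal_0$ be the set of cubes whose generation lies in a given residue class modulo $N$. For a suitable class, $\Gamma''=\bigcup_{Z\in\Zcal_0}\partial Z$ satisfies $\Hn(\Gamma'')\leq CA^{n-1}V/N$. We fix $A$ and then $N$, depending only on $n$ and $\theta$, such that
\begin{equation}\label{cuts}
\Hn(\Gamma'\cup\Gamma'')\leq\theta V/2 .
\end{equation}

For $Z\in\Zcal$, let $\Mcal(Z)$ be a list, in some fixed order, of the motions $p_Q$ with $\ell(Q)\geq\ell(Z)/A$ and $\dist(Q,Z)\leq68\diam Z$. It has at most $CA^n$ entries. Let $x\in Z\cap Q_\eta\setminus K$ with $\ell(Z)\leq A\ell(R(x))$, and let $Q_j$ be the first cube in the chain of Step~2 with $\ell(Q_j)\geq\ell(Z)/A$. Then $q_{Z,x}\coloneqq p_{Q_j}$ belongs to $\Mcal(Z)$ and satisfies \eqref{drift}.

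The cubes of $\Zcal$ that contain a given $x\in Q_\eta\setminus K$ form a finite chain $Z_0\supset\dots\supset Z_k\eqqcolon Z(x)$, and one of them has side $A\ell(R(x))$. Let $k_0$ be the last index with $Z_{k_0}\in\Zcal_0$, or $k_0=0$ if there is none. The \emph{list of $x$} is the concatenation
\[
a,\ b,\ \Mcal(Z_{k_0}),\ \dots,\ \Mcal(Z_k).
\]
It depends only on $Z(x)$ and has at most $CNA^n$ entries.

\textit{Step 4: Definition of $w$.}
Let $t\in(2C_1\delta,T\delta)$, with $T$ to be chosen. We select the first entry $p$ of the list of $x$ that passes the test $|p(x)-\bar v(x)|<t$, and set $w(x)=p(x)$. Such an entry exists by \eqref{drift}. The first two assertions are then clear.

Let $\Gamma_t$ be the set of $x\in Q_\eta\setminus K$ such that, for some entry $p$ of the list of $x$, the number $t$ lies in the convex hull of $\{|p(x)-p_Q(x)|:Q\in\Wcal,\ x\in\overline Q\}$. We claim that the selected motion is constant near every $x\in Q_\eta\setminus(K\cup\Gamma'\cup\Gamma''\cup\Gamma_t)$.

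Let $Z'$ be the smaller of $Z_{k_0}$ and the grid cube of side $A\ell(R(x))$ containing $x$. Since $x\notin\Gamma'\cup\Gamma''$, the point $x$ is interior to $Z'$, and nearby points lie in the same cubes of $\Zcal_0$ as $x$. Their lists thus agree with the list of $x$ up to the end of $\Mcal(Z')$. This initial part contains $q_{Z',x}$, which passes the test at $x$. Since $x\notin\Gamma_t$, each entry of this part passes the test near $x$ if and only if it does so at $x$. The claim follows.

\textit{Step 5: Choice of $t$.}
We show that
\begin{equation}\label{average}
\int_{2C_1\delta}^\infty\Hn(\Gamma_t\setminus Y)\,\frac{\mathrm dt}t\leq C(n,A,N)\,V .
\end{equation}
If $x\in\partial Q\setminus Y$ with $Q\in\Wcal$, then $\omega_Q\leq\delta$, and each convex hull in the definition of $\Gamma_t$ has length at most $2\omega_Q$. Hence the boundaries of the Whitney cubes contribute at most $CNA^nS$ to \eqref{average}.

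In the interiors of the Whitney cubes we apply the coarea formula for Lipschitz functions to $|p-\bar v|$. Their contribution is at most
\[
\sum_{Z\in\Zcal}\sum_p\int_{\{Z(x)=Z,\ |p-\bar v|>2C_1\delta\}}\frac{|\nabla p-\nabla\bar v|}{|p-\bar v|}\dd x,
\]
where $p$ runs through the list belonging to $Z$. On the domain of integration, \eqref{drift} gives $|p(x)-q_{Z,x}(x)|\leq2|p(x)-\bar v(x)|$. The integrand is therefore at most
\[
\frac{G(x)}\delta+2\sum_{q\in\Mcal(Z),\,q\neq p}\frac{|\nabla(p-q)|}{|(p-q)(x)|}.
\]
The matrix $\nabla(p-q)$ is skew-symmetric. If it is nonzero, its normal form provides an affine subspace $E$ of codimension $2$ with $|\nabla(p-q)|\dist(x,E)\leq C|(p-q)(x)|$. So each quotient in the last sum has integral at most $C\ell(Z)^{n-1}$ over $Z$. Now \eqref{average} follows from \eqref{G} and \eqref{Zsum}.

Choose $T$ with $\log(T/(2C_1))\geq2C(n,A,N)/\theta$. Then $\Hn(\Gamma_t\setminus Y)\leq\theta V/2$ for some $t\in(2C_1\delta,T\delta)$. Together with \eqref{cuts} and Step~4, this proves the bound on $J_w$. Finally, consider for each of the countably many motions the open set of points in $Q_\eta\setminus K$ near which it is selected. These sets are disjoint and cover $Q_\eta$ up to a set of finite $\Hn$-measure, which contains their relative boundaries. Hence they form a Caccioppoli partition, and $w$ is piecewise rigid.
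\end{proof}

\section{$\BD$-ellipticity and lower semicontinuity}\label{sec:main}
\subsection{Basic definitions}
Let $\Acal(a,b,\eta)$ be the set of functions $v\colon\R^n\to\R^n$ that belong to $\GSBD(Q_\eta)$ and agree with $u_{a,b,\eta}$ outside a compact subset of $Q_\eta$. We write $\Fcal(v,B)$ for the integral \eqref{energy} taken over $J_v\cap B$.

\begin{definition}[$\BD$-ellipticity]
We call $g$ \emph{$\BD$-elliptic} if $g(a,b,\eta)\leq\Fcal(w,Q_\eta)$ for all $a\neq b$, all $\eta\in\Sn$, and all piecewise rigid $w\in\Acal(a,b,\eta)\cap\SBV(Q_\eta;\R^n)$. Moreover,
\[
g_\BD(a,b,\eta)\coloneqq\inf\{\Fcal(w,Q_\eta):w\in\Acal(a,b,\eta)\text{ piecewise rigid with finitely many pieces}\}.
\]
\end{definition}

The test functions are those of \cite{EKM26}. In \cite{FPS21} they need not belong to $\SBV$. For bounded $g$ this makes no difference, since one can replace $w$ by $0$ on all but finitely many pieces at arbitrarily small cost.

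\begin{remark}\label{rem:usc}
The envelope does not depend on the choice of $Q_\eta$, because the midsection of one cube can be almost filled with the midsections of small copies of another. Under (H1) and (H2) it is upper semicontinuous, hence a Borel function. Indeed, let $w$ be a test function for $(a,b,\eta)$ whose pieces carry distinct motions, and let $(a',b',O\eta)$ be close to $(a,b,\eta)$, with a rotation $O$ close to the identity. In $Ow(O^Tx)$, replace the constants $Oa,Ob$ by $a',b'$. By dominated convergence, the energy of the resulting test function is close to that of $w$.
\end{remark}

\subsection{The cell formula}
For $M>0$ we define
\[
g_M(a,b,\eta)\coloneqq\inf_{v\in\Acal(a,b,\eta)}\Big\{M\int_{Q_\eta}|e(v)|\dd x+\int_{J_v\cap Q_\eta}\min\big\{g(v^+,v^-,\nu_v),M|[v]|\big\}\dd\Hn\Big\}.
\]

\begin{theorem}[Cell formula]\label{theo:cell}
If $g$ satisfies {\rm(H1)--(H3)}, then $\sup_Mg_M=g_\BD$.
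\end{theorem}

Clearly $g_M\leq g_\BD\leq g$. For the rest of this subsection we fix $(a,b,\eta)$ and write $u_0=u_{a,b,\eta}$, $\Acal=\Acal(a,b,\eta)$ and $\alpha=\sup_Mg_M(a,b,\eta)$. The constants $C$ may now depend also on $c$, $\vt$ and $|a-b|$. We use the gauges
\[
\psi_M(t)\coloneqq\min\{\vt(t),Mt,M\}.
\]
Given $v\in\Acal$, a gauge $\psi$, and positive parameters $h,D,\delta_0,\kappa$, let $K_0$ be the set of $x\in\R^n$ such that, for all dyadic $r\leq h$,
\begin{equation}\label{K0}
\mu_v^\psi(Q(x,r))\leq Dr^{n-1}\qquad\text{and}\qquad Q(x,r)\text{ is not almost rigid}.
\end{equation}
Both conditions are closed in $x$, so $K_0$ is closed. In the next proposition it is essential that the parameters are chosen before $\delta$ and $H$.

\begin{proposition}[Good competitors]\label{prop:good}
Let $\eps\in(0,\frac12)$. There are a dyadic number $h\leq\eps/10$ and $D,\delta_0,\kappa>0$ with the following property. For all $\delta\in(0,1)$ and $H\geq1$, there exist $v\in\Acal$ and a gauge $\psi$ such that, with $\mu=\mu_v^\psi$,
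\begin{itemize}
\item[$i)$] $\psi_1\leq\psi\leq\vt$, and $\psi(t)\geq\min\{\vt(t),H\}$ for $t\geq\delta$;
\item[$ii)$] $\{v\neq u_0\}\Subset(1-\eps)Q_\eta$ and $\int_{J_v\cap Q_\eta}\min\{g(v^+,v^-,\nu_v),\psi(|[v]|)\}\dd\Hn\leq\alpha+C\eps$;
\item[$iii)$] $\mu(3Q_\eta)\leq C$, and $\mu(Q(x,h))\leq Dh^{n-1}$ for all $x\in\R^n$;
\item[$iv)$] $\mu(Q_\eta\setminus K_0)\leq C\eps$, and $K_0$ coincides with $\eta^\perp$ outside $(1-\eps+h)Q_\eta$.
\end{itemize}
\end{proposition}
\begin{proof}
Replacing $v\in\Acal$ by $v(\cdot/(1-\eps))$ achieves $\{v\neq u_0\}\Subset(1-\eps)Q_\eta$ and increases each of the energies below by at most $C\eps$. We always choose $D\geq\vt(|a-b|)$, $\kappa\leq\frac18$, and $\delta_0$ small compared with $|a-b|$. By \eqref{affine}, no cube centered on $\eta^\perp$ is then almost rigid for $u_0$. This gives the second part of $iv)$.

\textit{Step 1: The case in which $\vt$ is a gauge.}
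Take $\psi=\vt$, and let $v$ be a rescaled almost minimizer for $g_M$ with $M=\vt'(0)/\eps$. Then $g(v^+,v^-,\nu_v)\leq M|[v]|$. We obtain $ii)$, as well as $\mu(3Q_\eta)\leq C$ and $\mu(Q_\eta\setminus J_v)\leq C\eps$. Let $\kappa=\frac18$. At $\Hn$-a.e.\ $x\in J_v$, the quotient $\mu(Q(x,r))/r^{n-1}$ is bounded in $r$. By \eqref{affine}, small cubes $Q(x,r)$ are not almost rigid once $C\delta_0<|[v](x)|$. Choosing $\delta_0$ small, then $h$ small, and then $D$ large, we obtain $iii)$ and $\mu(Q_\eta\cap J_v\setminus K_0)\leq\eps$.

From now on we assume that $\vt$ is not a gauge. This means that $\vt(t)/t\to\infty$ as $t\to0$, so that $\psi_M'(0)=M$.

\textit{Step 2: Two levels of penalization.}
Set
\[
\mathcal G_M(v,B)=M\int_B|e(v)|\dd x+\int_{J_v\cap B}\min\{g(v^+,v^-,\nu_v),\psi_M(|[v]|)\}\dd\Hn .
\]
By (H3), $c\mu_v^{\psi_M}\leq\mathcal G_M(v,\cdot)\leq\mu_v^{\psi_M}$. As $M\to\infty$, the infima of $\mathcal G_M(\cdot,Q_\eta)$ over $\Acal$ increase to some $\alpha'\leq\alpha$. Fix $M\geq1$ for which the infimum is at least $\alpha'-\eps$. For every $N\geq M$ there is $v\in\Acal$ with
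\[
\{v\neq u_0\}\Subset(1-\eps)Q_\eta\qquad\text{and}\qquad\mathcal G_N(v,Q_\eta)\leq\alpha'+C\eps .
\]
We take $\psi=\psi_N$ with $N\geq H/\delta$. Then $i)$ and $ii)$ hold, and $\mu(3Q_\eta)\leq C$. Let $\beta=2^{-n-4}c$. Fix a dyadic $h\leq\eps/10$, and then $D\geq2^{n-1}M/\beta$ so large that $iii)$ holds for every $N$. It remains to find $\delta_0$ and $\kappa$, independent of $N$, such that $\mu(Q_\eta\setminus K_0)\leq C\eps$ for all large $N$.

\textit{Step 3: Removable cubes.}
Call $Q=Q(x,r)$, with $x\in(1-\eps)Q_\eta$ and $r\leq h$, \emph{removable} if there is a rigid motion $p$ with
\begin{equation}\label{removable}
\mu(Q)\leq2^{n+1}\mu(\tfrac12Q)\qquad\text{and}\qquad\frac1r\int_Q\psi_M(|v-p|)\dd y\leq\beta\mu(Q).
\end{equation}
In this case there is $r'\in(r/2,r)$ such that $v$ is approximately continuous $\Hn$-a.e.\ on $\partial Q(x,r')$ and $\int_{\partial Q(x,r')}\psi_M(|v-p|)\dd\Hn\leq4\beta\mu(Q)$.

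Given finitely many disjoint removable cubes $Q_i$, replace $v$ by $p_i$ on each $Q(x_i,r_i')$. The new function $v'$ lies in $\Acal$. Since $\mathcal G_M\leq\mathcal G_N$,
\begin{align*}
\alpha'-\eps\leq\mathcal G_M(v',Q_\eta)&\leq\mathcal G_N(v,Q_\eta)-c\sum_i\mu(\tfrac12Q_i)+4\beta\sum_i\mu(Q_i)\\
&\leq\alpha'+C\eps-2^{-n-2}c\sum_i\mu(Q_i).
\end{align*}
Thus $\sum_i\mu(Q_i)\leq C\eps$. By Besicovitch's covering theorem, the centers of the removable cubes lie in a set of $\mu$-measure at most $C\eps$. Also $\mu(Q_\eta\setminus(1-\eps)Q_\eta)\leq C\eps$. It therefore suffices to show that $\mu$-a.e.\ $x\in(1-\eps)Q_\eta\setminus K_0$ is such a center.

\textit{Step 4: Finding a removable cube.}
Let $\Theta(r)=\mu(Q(x,r))/r^{n-1}$. Suppose first that $\Theta(r)>D$ for some dyadic $r\leq h$, and take the largest such $r$. Then $2r\leq h$ by $iii)$, and $\Theta(2r)\leq D$. The cube $Q=Q(x,2r)$ satisfies $\mu(Q)\leq2^{n-1}\mu(\frac12Q)$ and $M(2r)^{n-1}\leq\beta Dr^{n-1}\leq\beta\mu(Q)$. As $\psi_M\leq M$, it is removable with $p=0$.

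Otherwise $\Theta(r)\leq D$ for all dyadic $r\leq h$, and $Q(x,r_0)$ is almost rigid for some dyadic $r_0\leq h$. Let $r\leq r_0$ be the largest dyadic number for which $Q=Q(x,r)$ satisfies the first inequality in \eqref{removable}. For $\mu$-a.e.\ $x$, it exists and $\Theta(r)>0$, because $\liminf_{\rho\to0}\mu(Q(x,\rho))/\rho^n>0$. Between $r_0$ and $r$, the density drops by a factor of at least $4$ at each step. Hence
\begin{equation}\label{drop}
\Theta(r)\leq Dr/r_0 .
\end{equation}
Let $\kappa_1\in(0,\frac18]$ and $s=\kappa_1\Theta(r)/M$, and suppose that some rigid motion $p$ satisfies
\begin{equation}\label{goal}
|\{y\in Q:|v-p|>s\}|\leq\kappa_1|Q|.
\end{equation}
Lemma~\ref{lem:poincare}\,$ii)$ for the gauge $\psi_M$ then gives $\frac1r\int_Q\psi_M(|v-p|)\dd y\leq C(\kappa_1+\kappa_1^{1/n})\mu(Q)$. We fix $\kappa_1=\kappa_1(n,c)$ so small that \eqref{goal} makes $Q$ removable.

By Lemma~\ref{lem:poincare}\,$i)$ for the gauge $\psi_N$, there is $p$ for which the left-hand side of \eqref{goal} is at most
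\[
\frac{C\Theta(r)}{\psi_N(s)}|Q|=\frac{CM}{\kappa_1}\max\Big\{\frac s{\vt(s)},\frac1N,\frac sN\Big\}|Q| .
\]
Since $s/\vt(s)\to0$ as $s\to0$, there are $\Theta_0\in(0,D)$ and $N_0$, both independent of $N$ and $x$, such that \eqref{goal} holds whenever $\Theta(r)\leq\Theta_0$ and $N\geq N_0$.

If $\Theta(r)>\Theta_0$, then $r\geq r_0\Theta_0/D$ by \eqref{drop}. We choose $\delta_0\leq\kappa_1\Theta_0/M$ and $\kappa=\kappa_1(\Theta_0/D)^n$. Then \eqref{goal} follows from the almost rigidity of $Q(x,r_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:cell}]
Let $\eps\in(0,\frac12)$, and let $h,D,\delta_0,\kappa$ be given by Proposition~\ref{prop:good}. We show that $g_\BD(a,b,\eta)\leq\alpha+C\eps$.

\textit{Step 1: Choice of the constants.}
Every function $v$ provided by Proposition~\ref{prop:good} satisfies $\mu_v^{\psi_1}(3Q_\eta)\leq C$. Let $K\subset K_0$ be closed, and consider its Whitney cubes that meet $2Q_\eta$. A flat cube with $\Lambda\ell(Q)\leq h$ is regular, and the cubes with $\Lambda\ell(Q)>h$ satisfy $\sum\ell(Q)^{n-1}\leq C/h$. By Proposition~\ref{prop:flat} for the gauge $\psi_1$, the quantity $W$ of Section~\ref{subsec:whitney} is thus bounded by some $W_0\geq1$ that does not depend on $\delta$, $H$, $v$ or $K$.

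Set $\theta=1$ if $\vt(0+)=0$, and $\theta=\eps/W_0$ otherwise. Let $T=T(n,\theta)$ be as in Proposition~\ref{prop:round}. For all small $\delta$,
\begin{equation}\label{delta}
\theta W_0\,\vt(3T\delta)\leq C\eps\qquad\text{and}\qquad\vt(3T\delta)\leq C\vt(\delta).
\end{equation}
Indeed, in the first case $T$ depends only on $n$ and $\vt(3T\delta)\to0$. In the second case $\vt(3T\delta)\leq2\vt(0+)$ for small $\delta$.

Let $C_2=C_2(n)$ be the constant in \eqref{onK} and \eqref{omega} below. By (H2), we can fix $\delta\in(0,1)$ such that \eqref{delta} holds, $4T\delta\leq\min\{\delta_0,|a-b|\}$, and
\begin{equation}\label{cont}
g(a'',b'',\nu)\leq g(a',b',\nu)+\eps\psi_1(\delta_0)
\end{equation}
whenever $|a'-b'|\geq\delta_0$, $\vt(|a'-b'|)\leq C_2D$, and $|a''-a'|,|b''-b'|\leq T\delta$. Take $v$, $\psi$ and $\mu$ from Proposition~\ref{prop:good} for this $\delta$ and some $H>1+C_2D+\vt(\delta)$. Then
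\begin{equation}\label{equal}
\psi(\delta)=\vt(\delta),\qquad\text{and}\qquad\psi(t)=\vt(t)\quad\text{if }t\geq\delta\text{ and }\psi(t)\leq C_2D .
\end{equation}

\textit{Step 2: The part of the crack that is kept.}
For $x\in K_0$ and dyadic $r\leq h$, Lemma~\ref{lem:poincare}\,$i)$ gives $C\mu(Q(x,r))\geq\kappa\psi(\delta_0)r^{n-1}$. By \cite[Theorem 2.56]{AFP00}, $\Hn\mres K_0$ is bounded by a multiple of $\mu$. Hence $K_0$ has locally finite $\Hn$-measure and $|K_0|=0$. It follows that $\mu(K_0\setminus J_v)=0$, and then that $\Hn(K_0\setminus J_v)=0$. Letting $r\to0$ in \eqref{K0}, we find
\begin{equation}\label{onK}
|[v]|\geq\delta_0\quad\text{and}\quad\psi(|[v]|)\leq C_2D\qquad\Hn\text{-a.e.\ on }K_0 .
\end{equation}
By \eqref{equal}, $\psi(|[v]|)=\vt(|[v]|)\geq g(v^+,v^-,\nu_v)$ there. Consequently
\begin{equation}\label{energyK}
\Fcal(v,K_0\cap Q_\eta)\leq\alpha+C\eps,\qquad\Hn(K_0\cap Q_\eta)\leq C/\psi_1(\delta_0).
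\end{equation}
For $R\geq\max\{|a|,|b|\}$, let $K$ be the closed set of $x\in K_0$ such that
\begin{equation}\label{bounded}
|\{y\in Q(x,r):|v|>R\}|\leq(r/\Lambda)^n
\end{equation}
for all dyadic $r\leq h$. These sets increase with $R$, and their union contains $K_0\cap J_v$. We fix $R$ so large that $\mu(Q_\eta\setminus K)\leq C\eps$ and that \eqref{bounded} holds for $r=h$ and every $x\in\R^n$. Outside $(1-\eps+h)Q_\eta$, the set $K$ coincides with $\eta^\perp$. Therefore
\begin{equation}\label{rest}
\mu(\R^n\setminus K)\leq C\eps .
\end{equation}

\textit{Step 3: Rigid motions on the Whitney cubes of $K$.}
For each $Q\in\Wcal$, the cube $5Q$ lies in a cube $Q(x,r)$ with $r\leq\Lambda\ell(Q)$, where either $r=h$, or $x\in K$ and $r\leq h$ is dyadic. This follows from \eqref{whitney}. Thus $\mu(5Q)\leq D(\Lambda\ell(Q))^{n-1}$, and $|v|\leq R$ on at least half of $5Q$. Lemma~\ref{lem:poincare}\,$iii)$ provides rigid motions $p_Q$ with
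\begin{equation}\label{pQ}
\int_{5Q}\psi(|v-p_Q|)\dd x\leq C\ell(Q)\mu(5Q),\qquad\|p_Q\|_{5Q}\leq CR .
\end{equation}
Define $\bar v$, $\omega_Q$, $Y$ and $S$ as in Section~\ref{subsec:whitney}. The function $\bar v$ is bounded. It equals $u_0$ a.e.\ outside $(1-\frac\eps2)Q_\eta$, because $v$ is constant on $5Q$ for every $Q\in\Wcal$ meeting that region.

If $Q'$ touches $Q$, then $Q\subset5Q\cap5Q'$ up to a null set. By \eqref{affine} and \eqref{pQ}, $\psi(\omega_Q)\ell(Q)^{n-1}$ is at most a dimensional constant times the sum of $\mu(5Q')$ over these cubes $Q'$, including $Q$ itself. Together with \eqref{rest}, this gives
\begin{equation}\label{omega}
\psi(\omega_Q)\leq C_2D,\qquad\sum_{Q\in\Wcal}\psi(\omega_Q)\ell(Q)^{n-1}\leq C\eps .
\end{equation}
Since $\psi(\delta)\min\{t/\delta,1\}\leq\psi(t)$, we deduce from \eqref{equal} that
\begin{equation}\label{S}
\vt(\delta)S\leq C\eps,\qquad\sum_{\omega_Q>\delta}\vt(\omega_Q)\ell(Q)^{n-1}\leq C\eps .
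\end{equation}

For $\Hn$-a.e.\ $x\in K$ we have $\mu(Q(x,r)\setminus K)=o(r^{n-1})$ as $r\to0$. The Whitney cubes meeting $Q(x,r)$ have side at most $r$, so \eqref{pQ} yields
\[
\int_{Q(x,r)}\psi(|v-\bar v|)\dd y\leq Cr\,\mu(Q(x,Cr)\setminus K)=o(r^n).
\]
Hence $\bar v$ and $v$ have the same one-sided approximate limits $\Hn$-a.e.\ on $K$.

\textit{Step 4: The piecewise rigid competitor.}
Let $w$ be given by Proposition~\ref{prop:round}. It is bounded and equals $u_0$ near $\partial Q_\eta$. At $\Hn$-a.e.\ point of $J_w\cap K$ we can take $\nu_w=\nu_v$, and then $|w^\pm-v^\pm|\leq T\delta$ by Step~3. From \eqref{cont}--\eqref{energyK} we obtain
\[
\Fcal(w,K\cap Q_\eta)\leq\alpha+C\eps .
\]
On $J_w\setminus(K\cup Y)$ we have $|[w]|\leq3T\delta$, and on $J_w\cap\partial Q$ we have $|[w]|\leq2T\delta+\omega_Q$ for each $Q\in\Wcal$. By (H1), the subadditivity of $\vt$, \eqref{delta} and \eqref{S},
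\[
\Fcal(w,Q_\eta\setminus K)\leq\vt(3T\delta)\,(\theta W_0+CS)+C\sum_{\omega_Q>\delta}\vt(\omega_Q)\ell(Q)^{n-1}\leq C\eps .
\]
Finally, let $(P_j)_j$ be the Caccioppoli partition of $w$, arranged so that distinct pieces carry distinct motions. Replace $w$ by $0$ on $\bigcup_{j>m}P_j$. For large $m$ this preserves the boundary values. It increases the energy by at most $\vt(\|w\|_{L^\infty})$ times the sum of the perimeters of the sets $P_j$ with $j>m$, which tends to $0$. Thus $g_\BD(a,b,\eta)\leq\alpha+C\eps$.
\end{proof}

\subsection{Characterization results}
\begin{proposition}[Lower bound]\label{prop:lower}
Let $g$ satisfy {\rm(H1)} and {\rm(H2)}, and let $u_k\to u$ $\vt$-weakly. Then
\[
\int_{J_u}g_\BD(u^+,u^-,\nu_u)\dd\Hn\leq\liminf_{k\to\infty}\Fcal(u_k).
\]
\end{proposition}
\begin{proof}
For $\eps\in(0,1)$, the density $g+\eps\vt(|a-b|)$ satisfies (H1)--(H3) with $2\vt$ in place of $\vt$. Its envelope is at least $g_\BD$, and it changes $\Fcal(u_k)$ by $O(\eps)$, uniformly in $k$. We may therefore assume (H3).

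Pass to a subsequence along which the lower limit is a limit, and along which the measures $\Fcal(u_k,\cdot)$ and $|e(u_k)|\Lcal^n$ converge weakly$^*$ to measures $\lambda$ and $\gamma$. By equi-integrability, $\gamma$ is absolutely continuous. So $\gamma(Q(x,r))=o(r^{n-1})$ for $\Hn$-a.e.\ $x\in J_u$. Let $J\subset J_u$ be a Borel set of finite $\Hn$-measure, and let $\varphi$ be the density of $\lambda$ with respect to $\Hn\mres J$. It suffices to prove that $\varphi\geq g_\BD(u^+,u^-,\nu_u)$ a.e.\ on $J$.

Let $x\in J$, and write $(a,b,\eta)=(u^+(x),u^-(x),\nu_u(x))$ and $u_0=u_{a,b,\eta}$. As $J$ is rectifiable, for a.e.\ $x$ we have $r^{1-n}\lambda(x+r\overline{Q_\eta})\to\varphi(x)<\infty$. A diagonal argument gives $r_j\to0$ and $k_j\to\infty$ such that $v_j(y)=u_{k_j}(x+r_jy)$ satisfies
\[
v_j\to u_0\text{ in measure on }Q_\eta,\qquad\int_{Q_\eta}|e(v_j)|\dd y\to0,\qquad\limsup_{j\to\infty}\Fcal(v_j,Q_\eta)\leq\varphi(x).
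\]
Fix $M>0$ and $s\in(0,1)$, and let $\psi(t)=\min\{\vt(t),Mt\}$. By (H3) and Lemma~\ref{lem:poincare}\,$iv)$, $\int_{Q_\eta}\psi(|v_j-u_0|)\dd y\to0$. Choose $\rho_j\in(1-s,1)$ such that $v_j$ is approximately continuous a.e.\ on $\partial(\rho_jQ_\eta)$ and $\int_{\partial(\rho_jQ_\eta)}\psi(|v_j-u_0|)\dd\Hn\to0$. Testing $g_M$ with the function that equals $v_j$ in $\rho_jQ_\eta$ and $u_0$ elsewhere, we find
\[
g_M(a,b,\eta)\leq\varphi(x)+ns\,\vt(|a-b|).
\]
Let $s\to0$ and $M\to\infty$, and apply Theorem~\ref{theo:cell}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:lsc}]
If $g$ is $\BD$-elliptic, then $g_\BD=g$, and Proposition~\ref{prop:lower} gives lower semicontinuity.

The converse is the usual tiling argument \cite{AFP00,FPS21}. Let $w\in\Acal(a,b,\eta)\cap\SBV(Q_\eta;\R^n)$ be piecewise rigid. Since $\vt(t)\leq\vt(1)(1+t)$, the integral of $\vt(|[w]|)$ over $J_w\cap Q_\eta$ is finite. After a translation, $rQ_\eta\subset\Omega$ for some $r>0$. Cover the midsection of $rQ_\eta$ with $k^{n-1}$ cubes of side $r/k$ centered on $\eta^\perp$. Let $u_k$ be a rescaled copy of $w$ in each of them, and $u_k=u_{a,b,\eta}$ elsewhere. Then $u_k\to u_{a,b,\eta}$ $\vt$-weakly, and
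\[
\Fcal(u_k)-\Fcal(u_{a,b,\eta})=r^{n-1}\big(\Fcal(w,Q_\eta)-g(a,b,\eta)\big).
\]
By lower semicontinuity, the right-hand side is nonnegative.
\end{proof}

The last sequence has $e(u_k)=0$ and jump sets of bounded area. So the equivalence persists if one admits only sequences that are bounded in $\GSBD^p(\Omega)$, the space of $u\in\GSBD(\Omega)$ with $\|e(u)\|_{L^p}+\Hn(J_u)<\infty$.

\begin{proof}[Proof of Theorem~\ref{theo:relax}]
By Proposition~\ref{prop:lower}, only the recovery sequence has to be constructed. The measure $\sigma=\vt(|[u]|)\Hn\mres J_u$ is finite by (H3). Set $\sigma'=g_\BD(u^+,u^-,\nu_u)\Hn\mres J_u$, and fix $\eps\in(0,\frac14)$.

For $x\in J_u$, define $(a,b,\eta)$ and $u_0$ as above, and let $u_r(y)=u(x+ry)$. For $\sigma$-a.e.\ $x$, as $r\to0$, we have $u_r\to u_0$ in measure and $\|e(u_r)\|_{L^1(Q_\eta)}\to0$. Moreover, the blow-ups of $\sigma$ and $\sigma'$ converge to $\vt(|a-b|)\Hn\mres\eta^\perp$ and $g_\BD(a,b,\eta)\Hn\mres\eta^\perp$. Choose a piecewise rigid $w$ with finitely many pieces such that $\{w\neq u_0\}\Subset(1-2\eps)Q_\eta$ and
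\[
\Fcal(w,Q_\eta)\leq g_\BD(a,b,\eta)+C\eps\,\vt(|a-b|).
\]
Apply Lemma~\ref{lem:poincare}\,$iv)$ with $\psi(t)=\min\{\vt(t),t\}$. It yields $\rho_r\in(1-\eps,1)$ such that $u_r-u_0$ has a two-sided trace $\phi_r$ on $\partial(\rho_rQ_\eta)$ with
\[
\int_{\{|\phi_r|\leq1\}}|\phi_r|\dd\Hn+\int_{\{|\phi_r|>1\}}\vt(|\phi_r|)\dd\Hn\to0 .
\]
By Gagliardo's extension theorem and a cut-off, there are $\zeta_r\in W^{1,1}(\rho_rQ_\eta;\R^n)$ with trace $\phi_r\chi_{\{|\phi_r|\leq1\}}$ that vanish on $(1-2\eps)Q_\eta$ and satisfy $\|\zeta_r\|_{W^{1,1}}\to0$. Let $z_r=w+\zeta_r$ in $\rho_rQ_\eta$, and $z_r=u_r$ elsewhere. Then $\|e(z_r)\|_{L^1(Q_\eta)}\to0$, and by (H1),
\[
\limsup_{r\to0}\Fcal(z_r,Q_\eta)\leq g_\BD(a,b,\eta)+C\eps\,\vt(|a-b|).
\]
For small $r$ we can thus modify $u$ compactly inside $Q=x+rQ_\eta$ so that the surface energy in $Q$ is at most $\sigma'(Q)+C\eps\sigma(Q)$, and the $L^1$-norm of the strain in $Q$ is at most $\eps\sigma(Q)$.

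Let $U\subset\Omega$ be open with $J_u\subset U$ and $|U|+\int_U|e(u)|\dd x\leq\eps$. By Morse's covering theorem (see \cite{FL07}), finitely many disjoint such cubes in $U$ cover $J_u$ up to $\sigma$-measure $\eps$. Modifying $u$ in each of them gives a function $u^\eps$ with
\[
|\{u^\eps\neq u\}|\leq\eps,\qquad\|e(u^\eps)-e(u)\|_{L^1}\leq\eps+\eps\sigma(\Omega),\qquad\Fcal(u^\eps)\leq\sigma'(\Omega)+C\eps\sigma(\Omega)+\eps .
\]
In view of (H3), $u^\eps\to u$ $\vt$-weakly along any sequence $\eps\to0$.
\end{proof}

We now add a bulk term. Recall that $f\colon\R^{n\times n}_{\rm sym}\to\R$ is \emph{symmetric quasiconvex} if $\xi\mapsto f(\frac12(\xi+\xi^T))$ is quasiconvex.

\begin{corollary}[Bulk and surface energies]
Let $\Omega$ have Lipschitz boundary and $1<p<\infty$. Let $f$ be continuous with $C^{-1}|\xi|^p\leq f(\xi)\leq C(1+|\xi|^p)$ for some $C>0$, and let $g$ satisfy {\rm(H1)--(H3)} with $\vt(0+)>0$. Then
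\[
u\mapsto\int_\Omega f(e(u))\dd x+\Fcal(u)
\]
is lower semicontinuous on $\GSBD^p(\Omega)$ with respect to convergence in measure if and only if $f$ is symmetric quasiconvex and $g$ is $\BD$-elliptic.
\end{corollary}
\begin{proof}
Necessity follows by restriction to Sobolev functions and to piecewise rigid functions. Conversely, a sequence of bounded energy that converges in measure is bounded in $\GSBD^p(\Omega)$ and converges $\vt$-weakly. Along such sequences, symmetric quasiconvex integrals of $p$-growth are lower semicontinuous \cite{CC23,FPS23}. The surface term is lower semicontinuous by Theorem~\ref{theo:lsc}.
\end{proof}

Our last example shows that, for unbounded densities, a bound on the area of the cracks cannot replace the bound on the jumps. This happens already in the class studied in \cite{EKM26}.

\begin{example}\label{ex:wedge}
Let $n=2$ and $g(a,b,\eta)=|(a-b)\cdot\eta|$. This density is symmetric biconvex, hence $\BD$-elliptic \cite[Theorem 1.2]{EKM26}, and Theorem~\ref{theo:lsc} applies with $\vt(t)=t$. On $\Omega=(0,1)\times(-1,1)$, let $u=u_{e_2,0,e_2}$. Let $u_k=-ke_1$ on the wedge $\{0<x_2<x_1/k\}$, and $u_k=u$ elsewhere. The functions $u_k$ are piecewise constant, converge to $u$ in measure, and satisfy $\mathcal H^1(J_{u_k})\leq3$. Their jumps $-ke_1$ and $ke_1+e_2$ are tangent to the two sides of the wedge. Hence $\Fcal(u_k)=0$, whereas $\Fcal(u)=1$.
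\end{example}

\end{document}
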